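# Finite-time blow-up for the SQG equation with a smooth, compactly supported force

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a force $F\in C_c^\infty((0,\infty)\times\mathbb R^2)$ for which the solution of the inviscid surface quasi-geostrophic equation starting from rest becomes singular in finite time. The proof covers every generalized SQG equation with $0<\alpha<2$. The singularity is produced by an infinite cascade of filament instabilities.

## 1. Introduction

For $0<\alpha<2$ consider, on $\mathbb R^2$,
$$
\mathcal N(\theta):=\partial_t\theta+u[\theta]\cdot\nabla\theta=F,\qquad u[\theta]=\nabla^\perp\big(|\cdot|^{-\alpha}*\theta\big),\qquad \nabla^\perp=(-\partial_2,\partial_1). \tag{1.1}
$$
Up to a constant factor, $u[\theta]=\nabla^\perp(-\Delta)^{\alpha/2-1}\theta$. The case $\alpha=1$ is the surface quasi-geostrophic (SQG) equation, and $\alpha=0$ corresponds to the 2D Euler equation. Since Constantin, Majda and Tabak [7], the central question has been whether smooth solutions can become singular.

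### Previous results

Castro, Córdoba and Gómez-Serrano [4] constructed the first nontrivial global smooth SQG solutions. Travelling waves, further global solutions and nonradial steady states followed [13, 5, 6]. In the direction of blow-up, the strongest results known to us are the following.

* He and Kiselev [15] found smooth SQG solutions that either blow up or grow exponentially.
* On the half-plane, blow-up is known for small $\alpha$, for patches (Kiselev, Ryzhik, Yao and Zlatoš [17]) and for smooth data (Zlatoš [21]). The boundary is essential in these proofs.
* There are singular solutions of infinite energy [3], and unbounded patches that form a corner when $7/4<\alpha<2$ [12].
* For $1<\alpha<2$, Córdoba, Domínguez, Lucas-Manchón and Martínez-Zoroa [8] obtained finite-energy blow-up with datum and force in the Sobolev well-posedness regime. This range excludes SQG.

Blow-up with a smooth force was recently proved for the porous media and Boussinesq equations [10, 2, 1]. Blow-up without force has been obtained for 3D Euler and porous media [18, 20]. For SQG on the plane we know of no earlier blow-up theorem from smooth finite-energy data, with or without a smooth force. See [12, §1.2] for a recent survey.

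### The new result

**Theorem 1.** *Let $0<\alpha<2$. There are a force $F\in C_c^\infty((0,\infty)\times\mathbb R^2)$, a solution $\theta\in C^\infty([0,1)\times\mathbb R^2)$ of (1.1) supported in a fixed ball with $\theta(0)=0$, and times $t_n\uparrow1$, such that*
$$
|\nabla u[\theta](t_n,0)|\to\infty,\qquad \|\theta(t_n)\|_{C^\alpha}\to\infty .
$$
*The solution is bounded in $C^{\alpha'}$ for every $\alpha'<\alpha$, and it extends smoothly to $([0,1]\times\mathbb R^2)\setminus\{(1,0)\}$. In particular, for SQG, $\|\nabla\theta(t_n)\|_{L^\infty}\to\infty$.*

Here $C^\alpha$ means $C^1$ if $\alpha=1$ and $C^{1,\alpha-1}$ if $\alpha>1$.

**Remarks.**

1. The force is smooth in space and time through the singular time. The theorem is false for 2D Euler, which is globally regular under such forces.
2. The solution is unique in $C([0,t];H^4)$ for each $t<1$. The difference $w$ with another solution satisfies $\frac12\frac d{dt}\|w\|_2^2=-\int w\,u[w]\cdot\nabla\theta$. Symmetrizing the odd kernel of $u$ bounds the right side by $C_\theta\|w\|_2^2$.
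3. The rescaling $\lambda\theta(\lambda t,\cdot)$ makes the force arbitrarily small in any $C^m$, with blow-up at time $1/\lambda$.
4. We do not prove blow-up for $F=0$. That problem remains open.

### The mechanism

Suppose the flow has a hyperbolic point inside a region where $\theta$ is constant. The force inserts there a smooth bump of tiny amplitude $\varepsilon$. The flow draws it into a filament of width $\ell_0$, which generates a shear of strength $M=\varepsilon\ell_0^{-\alpha}$. Because $\alpha>0$, $M$ can be huge.

The filament is unstable. We seed waves just inside the unstable band, with growth rates of order $\sigma M$, $\sigma\ll1$, and let them reach relative amplitude $\delta$. They create Kelvin cat's eyes on the axis of the filament, with hyperbolic rate $\sqrt\delta\,M$.

We take $\delta$ slightly larger than $\sigma^2$. The waves are then still essentially linear, yet the new hyperbolic point stretches by an enormous factor before their amplitude changes appreciably. The bump has a flat top, so the eyes contain no gradient of $\theta$ and no nonlinear critical layer forms. The construction can therefore be repeated inside them.

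A cascade of filament instabilities was proposed as a route to SQG singularities on physical and numerical grounds [16, 19]. Adding layers one at a time and absorbing high-order residuals into the force is the strategy of Córdoba and Martínez-Zoroa [9, 10]. Our filament coordinates are in the spirit of [11], and the expansion about an unstable mode is in the spirit of [14]. As in [4], we use positivity and monotonicity of the kernels in the wave number. We mollify at each step, as in Nash iteration.

## 2. Reduction to an inductive step

Fix $\phi\in C_c^\infty((0,1)\times B_1)$, radial in space, with integral $1$. Below we fix constants $C_j\ge\|\nabla^j_{t,x}\phi\|_{L^1}$ once and for all. "Even" means invariant under $(x_1,x_2)\mapsto(-x_1,-x_2)$.

**Definition.** Let $L$ be large and $K=e^{\sqrt L}$. Let $\Theta$ be smooth and even on $(-\infty,1]\times\mathbb R^2$, let $t_*\in[1-1/L,1)$, and let $\mathbf d$ be a unit vector. For $|\xi|\le1/K$ and $t_*\le t\le1$, let $\gamma(t,\xi)$ be the trajectory of $V=u[\Theta]$ with $\gamma(t_*,\xi)=\xi\mathbf d$. We call $(\Theta,t_*,\mathbf d)$ an *$L$-stage* if:

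* **(S1)** $\operatorname{supp}\Theta(t)\subset B_K$, $|\gamma|\le K$, and $|\nabla_{t,x}^j\Theta|\le C_jK^{j+1}$ for all $j\ge0$.
* **(S2)** $\Theta(t,\cdot)$ is constant on each ball $B(\gamma(t,\xi),1/K)$.
* **(S3)** The angle between $\gamma_\xi(t,\xi)$ and $\gamma_\xi(1,0)$ is at most $\pi/4$.
* **(S4)** $|\gamma_\xi(t,\xi)|\ge K^{-1}|\gamma_\xi(t',\xi)|$ whenever $t'\le t$.
* **(S5)** $|\gamma_\xi|\le Ke^L$ everywhere, and $|\gamma_\xi(1,0)|\ge K^{-1}e^L$.

**Proposition 2.** *For each integer $m\ge2$ there is $L(m)$ with the following property. Let $L\ge L(m)$ and let $(\Theta,t_*,\mathbf d)$ be an $L$-stage. Then there is an $L^4$-stage $(\Theta'=\Theta+\vartheta,\,t_*',\,\mathbf d')$ with $t'_*>t_*$, whose curve satisfies $|\gamma'|\le1/L$, such that:*

* **(P1)** *$\vartheta=0$ for $t\le t_*$, and $\vartheta$ is supported in the ball of radius $\sup|\gamma|+1/L$ about the origin.*
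* **(P2)** *$\|\mathcal N(\Theta')-\mathcal N(\Theta)\|_{C^m((-\infty,1]\times\mathbb R^2)}+\sup_t\|\vartheta(t)\|_{C^{\alpha(1-1/m)}}\le1/L$.*
* **(P3)** *$|\nabla u[\Theta'](t'_*,0)|\ge L$ and $\|\Theta'(t_*')\|_{C^\alpha}\ge L$.*

**Proof of Theorem 1.** We first construct an initial stage. Let $\Theta_*\ne0$ be smooth and odd in each variable. In the first quadrant, let it be nonpositive and supported in $[1,2]^2$. On the horizontal axis its velocity is $(v(x),0)$, where
$$
v(x)=2\alpha\int_{[1,2]^2}y_2|\Theta_*(y)|\Big(|(x-y_1,y_2)|^{-\alpha-2}-|(x+y_1,y_2)|^{-\alpha-2}\Big)dy .
$$
For $x\ge0$ this is comparable to $x(1+x)^{-\alpha-4}$. Normalize $\Theta_*$ so that $v(x)=x+O(x^3)$.

Put $\Theta_0=L^2\chi_0(t)\Theta_*$, where $\chi_0$ is smooth, $\chi_0=0$ for $t\le1/4$ and $\chi_0=1$ for $t\ge1/2$. Take $t_*=1-1/L$ and $\mathbf d=(1,0)$. Fix the $C_j$ so that also $C_j\ge\|\nabla_{t,x}^j(\chi_0\Theta_*)\|_\infty$.

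The curve stays on the axis. For $\xi>0$, $\gamma$ increases in time, and
$$
\gamma\le CL,\qquad \gamma_\xi=v(\gamma)/v(\xi),\qquad v(\gamma)\le C\min(\gamma,1)\le C\xi e^L .
$$
Also $\gamma_\xi(1,0)=e^L$. Hence (S1)–(S5) hold for all large $L$.

Start from such a stage with $L_0\ge L(2)$ and put $L_{n+1}=L_n^4$. At step $n$ apply Proposition 2 with the largest $m=m_n\le n+2$ for which $L(m)\le L_n$. Then $m_n\to\infty$. We obtain stages $\Theta_n$ with starting times $t_n\uparrow1$, and $\Theta_{n+1}=\Theta_n$ for $t\le t_n$. So $\theta=\lim\Theta_n$ is smooth for $t<1$.

By (P2), $\mathcal N(\Theta_n)$ converges in every $C^m((-\infty,1]\times\mathbb R^2)$. The limit $F$ vanishes for $t\le1/4$ and has bounded support by (P1). Borel's lemma extends it past $t=1$ to an element of $C_c^\infty$.

Property (P3) gives the blow-up and (P2) gives the Hölder bounds. By (P1) the supports of the increments shrink to the point $(1,0)$, which gives smoothness elsewhere. ∎

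### Conventions for the proof of Proposition 2

Fix $m$ and an $L$-stage. Constants $C,c$ are independent of $L$ and of the stage.

We write $A\lesssim B$ if, for every $c>0$, we have $A\le e^{cL}B$ for large $L$. The threshold may depend on $c,\alpha,m$ and on the number of derivatives or iteration steps considered, but not on the stage. Thus $K^C\lesssim1$ and $L^C\lesssim1$.

We write $b=\mathcal T(A)$ if $b$ and each of its derivatives of fixed order are $\lesssim A$ in absolute value. By (S1), $V=\mathcal T(1)$. A function is *negligible* if it is $\mathcal T(e^{-NL})$ for every $N$.

The parameters are
$$
r=e^{-\alpha L/(20m)},\quad M=r^{-2},\quad R=r^{-1/3},\quad \sigma=R^{-\alpha/8},\quad \mu=\sigma^{\alpha/16},\quad \delta=\sigma^2\mu^{-2}.
$$
Since $\alpha<2$,
$$
\sigma\le\mu^8,\qquad \sigma^\alpha=\mu^{16},\qquad R^{-1},\,R^{-\alpha}\le\sigma^4,\qquad r\le\sigma^{12}. \tag{2.1}
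$$

## 3. A marginally unstable shear

Nothing in this section depends on $L$. Fix a smooth even function $f$ with $f=1$ on $[-1,1]$, $f'<0$ on $(1,2)$, and $f=0$ on $[2,\infty)$. It is the profile of the filament, and we also use it as a cutoff. Let $I=\{1\le|\rho|\le2\}$, and let $\mathcal C$ be the Fréchet space of smooth complex functions on $\mathbb R$ supported in $I$.

Writing $|\cdot|^{-\alpha}$ as an integral of Gaussians gives, for $k\neq0$,
$$
P_k(y):=\int_{\mathbb R}\frac{e^{ikz}\,dz}{(z^2+y^2)^{\alpha/2}}=c_\alpha\int_0^\infty e^{-\lambda y^2-k^2/(4\lambda)}\lambda^{(\alpha-3)/2}\,d\lambda ,\qquad c_\alpha>0.
$$
So $P_k(y)$ is positive and strictly decreasing in $|y|$ and in $|k|$. The operator $G_kb=P_k*b$ is the Fourier multiplier $c\,(k^2-\partial^2)^{(\alpha-2)/2}$.

As $k\to0$, $P_k-P_k(1)$ tends to
$$
P_0(y):=\int_{\mathbb R}\big[(z^2+y^2)^{-\alpha/2}-(z^2+1)^{-\alpha/2}\big]dz .
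$$
The Gaussian formula and the inequality $e^{-k^2/(4\lambda)}\le C(\lambda/k^2)^{(2-\alpha)/4}$ give
$$
|P_k-P_k(1)|\le|P_0|\in L^1_{\rm loc},\qquad |k|P_k(1)\le C|k|^{\alpha/2}. \tag{3.1}
$$

The shear generated by $f(x_2)$ is
$$
U(y):=-P_0*f'(y)=\int_1^2\big[P_0(y-s)-P_0(y+s)\big]\,|f'(s)|\,ds .
$$
It is smooth and odd, $U(y)>0$ for $y>0$, and $U'(0)>0$. Hence $q=-f'/U$ belongs to $\mathcal C$, is even, and is positive in the interior of $I$. The linearized operator at wave number $k\ne0$ is
$$
\mathcal L_kb=ik(Ub+f'G_kb)=ikU(1-qG_k)b .
$$
It acts on $\mathcal C$ and is smooth in $k\neq0$. We set $\mathcal L_0=0$.

**Lemma 3.** *There is $k_*>0$ such that, with $\mathcal L=\mathcal L_{k_*}$ and $\mathcal L'=\partial_k\mathcal L_k|_{k=k_*}$, the following hold.*

1. *$\mathcal L_{jk_*}$ is an isomorphism of $\mathcal C$ for every integer $|j|\ge2$.*
2. *There are $w_0,w_1\in\mathcal C$ with $\mathcal Lw_0=0$ and $\mathcal Lw_1=-w_0$. The function $w_0$ is real and even, and $\psi=G_{k_*}w_0$ is positive.*
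3. *There are continuous linear maps $\pi:\mathcal C\to\mathbb C$ and $Q:\mathcal C\to\mathcal C$ with $b=\pi(b)w_1+\mathcal LQb$ for all $b$. Moreover $\pi(w_1)=1$ and $\pi(\mathcal L'w_0)=1/\beta$ for some $\beta>0$.*

**Proof.** The operator $B_k=\sqrt q\,G_k\sqrt q$ on $L^2(I)$ is compact and self-adjoint, with a positive kernel. By the Perron–Frobenius theorem, $\|B_k\|$ is a simple eigenvalue with a positive eigenfunction. This eigenfunction is even by simplicity. The norm $\|B_k\|$ is continuous and strictly decreasing in $k>0$, and tends to $0$ as $k\to\infty$.

Testing with $\sqrt q\,|U|$ gives
$$
\langle G_k|f'|,|f'|\rangle=\langle G_kf',f'\rangle+4\int_1^2\!\!\int_1^2P_k(y+s)|f'(y)f'(s)|\,dy\,ds .
$$
As $k\to0$ the first term tends to $-\langle U,f'\rangle=\|\sqrt q\,U\|_2^2$, and the second stays bounded below by a positive constant. So $\|B_k\|>1$ for small $k$. Define $k_*$ by $\|B_{k_*}\|=1$. Let $\phi_*$ be the positive eigenfunction and put $w_0=\sqrt q\,\phi_*$. Then $w_0=q\psi$ and $\mathcal Lw_0=0$.

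The equation $(1-qG_k)b=b_1$ is equivalent to
$$
b=b_1+\sqrt q\,b_2,\qquad (1-B_k)b_2=\sqrt q\,G_kb_1 .
$$
It is uniquely solvable if $|k|>k_*$. For $k=k_*$ it is solvable exactly when $\int b_1\psi=0$. Since $G_k$ gains $2-\alpha$ derivatives, bootstrapping in $b=b_1+qG_kb$ shows that $b\in\mathcal C$ if $b_1\in\mathcal C$, with bounds. This proves (1), and identifies the range of $\mathcal L$ as $\{b:\int b\psi/U=0\}$.

The function $\phi_1=\phi_*/U$ is odd, and $1-B_{k_*}$ is positive and invertible on odd functions. Put $w_1=\frac i{k_*}\sqrt q\,(1-B_{k_*})^{-1}\phi_1$. Then $\mathcal Lw_1=-w_0$, and
$$
\int\frac{w_1\psi}U=\frac i{k_*}\langle(1-B_{k_*})^{-1}\phi_1,\phi_1\rangle,\qquad
\int\frac{(\mathcal L'w_0)\psi}U=-ik_*\big\langle\partial_kG_k|_{k_*}w_0,\,w_0\big\rangle .
$$
Both numbers lie in $i(0,\infty)$. Define $\pi(b)=\int b\psi U^{-1}\big/\int w_1\psi U^{-1}$. Let $Qb$ be the solution of $\mathcal LQb=b-\pi(b)w_1$ orthogonal to $w_0$. ∎

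## 4. The filament

### 4.1. The material curve

Rotate the plane so that $\gamma_\xi(1,0)$ points along the positive $x_1$-axis. By (S3), the curve is a graph $x_2=h(t,x)$ over an interval $\mathcal I(t)\subset[-K,K]$. The function $h$ is odd in $x$, $|h_x|\le1$, and $h_x(1,0)=0$. Put
$$
v=V_1(t,x,h),\qquad D=\partial_t+v\partial_x,\qquad\text{so that}\quad Dh=V_2(t,x,h).
$$
Define the width $\ell(t,x)$ by
$$
D\ell=-v_x\ell,\qquad \ell(t_*,\cdot)=r,
$$
and set
$$
\ell_0=\ell(1,0),\qquad \varepsilon=M\ell_0^\alpha .
$$
Along trajectories, $\ell\,\partial_\xi\gamma_1$ is constant. Hence (S3)–(S5) give
$$
\ell_0\lesssim\ell\lesssim r,\qquad e^{-2L}\le\ell_0\le e^{-L}\le r^{20},\qquad \varepsilon\le r^{20m-2},\qquad \varepsilon(1+\ell_0^{1-\alpha})\le r^2. \tag{4.1}
$$

**Lemma 4.** *The functions $h$, $v$ and $\log\ell$ are $\mathcal T(1)$. Let $n\in\{0,1\}$ and let $A$ be a number. If $(D+nv_x)b=\mathcal T(A)$ and $b(t_*)=\mathcal T(A)$, then $b=\mathcal T(A)$. Here $b$ may also depend on a parameter $\rho$.*

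**Proof.** By (S3) and (S4), along trajectories
$$
\exp\Big(-\int_{t'}^tv_x\Big)\le2K\qquad(t'\le t). \tag{4.2}
$$
Differentiate $Dh=V_2(t,x,h)$ in $x$ a total of $j\ge2$ times. The coefficient of $\partial_x^jh$ is
$$
jv_x+h_x\partial_2V_1-\partial_2V_2=(j+1)v_x,
$$
because $\operatorname{div}V=0$. Thus $(D+(j+1)v_x)\partial_x^jh$ is a polynomial in derivatives of $V$ and in $h_x,\dots,\partial_x^{j-1}h$. Initially $\partial_x^jh=0$. Induction and (4.2) give $|\partial_x^jh|\lesssim1$, and time derivatives follow from the equation. So $h,v=\mathcal T(1)$.

Similarly, $(D+(n+j)v_x)\partial_x^jb$ involves only the source and lower $x$-derivatives of $b$. The same induction proves the statement about $b$, and that statement applies to $\log\ell$. ∎

Since $\int_{t_*}^1v_x(t,0)\,dt\ge1$, we also have $1-t_*\gtrsim1$.

### 4.2. Strip coordinates

Let $\eta(t,x)=\mathcal T(r^2)$ be odd in $x$. It will account for the displacement of the curve by the filament itself. Put $H=h+\eta$ and
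$$
X(t,x,\rho)=(x,\;H+\ell\rho),\qquad x\in\mathcal I(t),\quad|\rho|\le3 .
$$
The Jacobian of $X$ is $\ell$. For $g$ supported inside this strip, define $\vartheta[g]$ by $\vartheta[g]\circ X=\varepsilon g$, extended by zero. Set
$$
\mathcal Sg(t,x,\rho)=\iint|X(t,x',\rho')-X(t,x,\rho)|^{-\alpha}g(t,x',\rho')\,dx'd\rho' .
$$
The stream function of $\vartheta[g]$ is $\varepsilon\mathcal S(\ell g)$. So its velocity has $(x,\rho)$-components
$$
\mathsf u_1[g]=-\frac\varepsilon\ell\,\partial_\rho\mathcal S(\ell g)=-\varepsilon\mathcal S(g_\rho),\qquad
\mathsf u_2[g]=\frac\varepsilon\ell\,\partial_x\mathcal S(\ell g). \tag{4.3}
$$
The two formulas for $\mathsf u_1$ agree because $\ell^{-1}\partial_\rho=\partial_{x_2}$ commutes with convolution.

Write $x'=x+z$ and $\rho'=\rho+\zeta$. Then
$$
\Delta:=X(t,x',\rho')-X(t,x,\rho)=\big(z,\;\kappa z+\ell(t,x)\zeta\big),\qquad
\kappa=\int_0^1(H_x+\rho'\ell_x)(t,x+\lambda z)\,d\lambda . \tag{4.4}
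$$
We have $|\kappa|\le2$ and $\kappa=\mathcal T(1)$. So $|\Delta|\ge cd$, where $d=|z|+\ell|\zeta|\lesssim1$. Every derivative of $\Delta$ in $(t,x,\rho)$ at fixed $(z,\zeta)$ is $\lesssim d$. Consequently, if $\mathcal G$ is smooth away from $0$ and homogeneous of degree $-a$, then
$$
\partial_z^j\,\mathcal G(\Delta)=\mathcal T(d^{-a-j})\quad\text{as a function of }(t,x,\rho). \tag{4.5}
$$
Now $\iint d^{-\alpha}dz\,d\zeta\lesssim1+\ell_0^{1-\alpha}$. Differentiating under the integral at fixed $(z,\zeta)$ and using (4.1), we get
$$
g=\mathcal T(A)\quad\Longrightarrow\quad\varepsilon\mathcal Sg=\mathcal T(r^2A). \tag{4.6}
$$
If $\eta$ changes by $\mathcal T(B)$, then $\Delta$ changes by $\mathcal T(B|z|)$. By the mean value theorem and (4.5), $\varepsilon\mathcal Sg$ then changes by $\mathcal T(r^2AB)$.

### 4.3. An accurate filament

Let $g^0$ solve $Dg^0=0$ with $g^0(t_*)=f(8Kx)f(\rho)$. By Lemma 4, $g^0=\mathcal T(1)$. By (4.2), $g^0=f(\rho)$ for $|x|\le cK^{-2}$, and its support stays at distance at least $cK^{-2}$ from the ends of $\mathcal I(t)$.

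**Lemma 5.** *There are an odd $\eta=\mathcal T(r^2)$ and a function $\bar g=g^0+\mathcal T(r)$, even under $(x,\rho)\mapsto(-x,-\rho)$, with the following properties. The difference $\bar g-g^0$ is supported in $\operatorname{supp}\nabla_{x,\rho}g^0$. The material derivative of the velocity $V+u[\vartheta[\bar g]]$ is*
$$
\bar D=D+a_1\partial_x+a_2\partial_\rho,\qquad a_1=V_1(t,X)-v+\mathsf u_1[\bar g],\qquad a_1,a_2=\mathcal T(r).
$$
*Finally, $\bar D\bar g=\mathcal T(r\ell_0^m)$.*

**Proof.** For any pair $(g,\eta)$ the material derivative has the stated form, with $a_1=V_1(t,X)-v+\mathsf u_1[g]$. Incompressibility reads $\ell_t+(\ell(v+a_1))_x+\ell\,\partial_\rho a_2=0$, and $\ell_t+(\ell v)_x=0$. Therefore
$$
a_2=\frac N\ell+\tilde a_2,\qquad \tilde a_2=-\frac1\ell\,\partial_x\int_0^\rho\ell a_1\,d\rho',
$$
where $N=\ell a_2|_{\rho=0}$ is given by
$$
\begin{aligned}
N&=V_2(t,x,H)-H_t-V_1(t,x,H)H_x+\varepsilon\partial_x\mathcal S(\ell g)|_{\rho=0}\\
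&=-(D+v_x)\eta+\mathcal Q(\eta)+\varepsilon\partial_x\mathcal S(\ell g)|_{\rho=0}.
\end{aligned}
$$
The Taylor remainder $\mathcal Q(\eta)$ is a combination of $\eta^2$ and $\eta\eta_x$, whose coefficients are $\mathcal T(1)$ functions of $(t,x,\eta)$. So we want to solve, approximately,
$$
Dg=\Phi_1:=-a_1g_x-\tilde a_2g_\rho,\qquad (D+v_x)\eta=\Phi_2:=\mathcal Q(\eta)+\varepsilon\partial_x\mathcal S(\ell g)|_{\rho=0}.
$$

If $g=\mathcal T(1)$ and $\eta=\mathcal T(r^2)$, then (4.6) gives $a_1,\tilde a_2,\Phi_1=\mathcal T(r)$ and $\Phi_2=\mathcal T(r^2)$. If two such pairs differ by $(\mathcal T(A),\mathcal T(rA))$, the corresponding $(\Phi_1,\Phi_2)$ differ by $(\mathcal T(rA),\mathcal T(r^2A))$.

Run the Picard iteration from $(g^0,0)$, keeping the data at $t_*$ fixed. By Lemma 4,
$$
g^{n+1}-g^n=\mathcal T(r^{n+1}),\qquad \eta^{n+1}-\eta^n=\mathcal T(r^{n+2}).
$$
The pair $(g^n,\eta^n)$ therefore satisfies both equations up to $\mathcal T(r^{n+1})$. In particular $N=\mathcal T(r^{n+1})$. Stop at a fixed $n$ with $r^n\le e^{-2(m+1)L}\le\ell_0^{m+1}$.

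The iteration preserves the symmetry. It also preserves the support condition, because $\Phi_1$ vanishes where $\nabla g$ does and $\operatorname{supp}\nabla g^0$ is invariant under the flow of $D$. ∎

From now on $\eta$, $X$ and $\mathcal S$ are fixed.

## 5. The wave

We add to $\bar g$ a perturbation $p$ that lives in a short final time window. With $\nabla=(\partial_x,\partial_\rho)$, define
$$
\mathcal Ap=\frac{\bar Dp+\mathsf u[p]\cdot\nabla\bar g}M,\qquad
\mathcal B(p,p')=\frac{\mathsf u[p]\cdot\nabla p'}M,\qquad
\mathcal R(p)=\mathcal Ap+\mathcal B(p,p).
$$
For $\vartheta=\vartheta[\bar g+p]$ we then have
$$
\big(\partial_t\vartheta+(V+u[\vartheta])\cdot\nabla\vartheta\big)\circ X=\varepsilon\big(\bar D\bar g+M\mathcal R(p)\big). \tag{5.1}
$$

### 5.1. Oscillatory terms

The *window* is the time interval on which
$$
s:=\sigma M(t-1)\in[-3L^2,0].
$$
Its duration is $\lesssim r$. So there is a fixed symmetric compact interval $\mathcal I_0$ that, throughout the window, contains the $x$-support of $\bar g$ and lies in the interior of $\mathcal I(t)$.

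We write $b=\mathcal O(A)$ if $|\partial_s^i(r\partial_x)^j\partial_\rho^lb|\lesssim A$ on the window for all fixed $i,j,l$. A $\mathcal T(A)$ function is $\mathcal O(A)$, and (4.6) holds with $\mathcal O$ in place of $\mathcal T$, by the same proof.

Let $\hat v=v+a_1|_{\rho=0}$. It is odd in $x$ and $\mathcal T(1)$. For $|x|\le5r$ define an odd phase $\varphi=\mathcal T(1)$ on the window by
$$
\varphi_t+\hat v\varphi_x=0,\qquad\varphi(1,x)=x .
$$
For $|x|\le5r$, any $\mathcal T(1)$ function of $(t,x)$ equals its value at $(1,0)$ plus $\mathcal O(r)$. In that region, therefore,
$$
\ell=\ell_0(1+\mathcal O(r)),\qquad H_x=\mathcal O(r),\qquad\varphi_x=1+\mathcal O(r),\qquad\bar g=f+\mathcal O(r). \tag{5.2}
$$
We call $\{|x|\le4r\}$ the *core*.

For $\nu=(\nu_1,\nu_2)\in\mathbb Z^2$ put
$$
j_\nu=\nu_1+\nu_2,\qquad n_\nu=\nu_1+4\nu_2,\qquad|\nu|=|\nu_1|+2|\nu_2|,
$$
$$
k_\nu=j_\nu k_*-n_\nu\beta\sigma^2,\qquad e_\nu=\exp(ik_\nu\varphi/\ell_0).
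$$
Only a finite set of $\nu$, independent of $L$, will occur. Note that $e_\nu e_{\nu'}=e_{\nu+\nu'}$ and $n_\nu\le|\nu|^2$. Also $|k_\nu|\ge c\sigma^2$ for $\nu\neq0$.

A *$\nu$-term of size $A$* is a smooth function $e_\nu b$ that vanishes for $s\le-2L^2$ and satisfies the following.

* If $\nu\ne0$: $b=\mathcal O(Ae^{|\nu|s})$, and $b$ is supported in $\{|x|\le2r+Cr^2,\ \rho\in I\}$.
* If $\nu=0$: $b=\mathcal O(A\ell_0/\ell)$, $b$ is supported in $\mathcal I_0\times[-2,2]$, and $b=0$ on $\{|x|\le4r,\ |\rho|\le1\}$.

**Lemma 6.**

1. *On the core, $v+a_1-\hat v=M\ell_0\big(U(\rho)+\mathcal O(\sigma^4)\big)$.*
2. *If $p$ is a $0$-term of size $1$, then $\mathsf u[p]=\mathcal O(\ell_0/\ell)$. On the core, $\mathsf u_1[p]=\mathcal O(M\ell_0)$.*
3. *If $p=e_\nu b$ is a $\nu$-term of size $1$ with $\nu\ne0$, then up to negligible functions*
$$
\mathsf u_1[p]=M\ell_0\,e_\nu\,\mathcal O(e^{|\nu|s}),\qquad
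\mathsf u_2[p]=Me_\nu\big(ik_\nu G_{k_\nu}b+\mathcal O(\sigma^4e^{|\nu|s})\big),
$$
*with amplitudes supported in $|x|\le2r+Cr^2$. Moreover $k_\nu G_{k_\nu}b=\mathcal O(e^{|\nu|s})$.*

**Proof.** Put $z=\ell_0Z$, and split $\mathcal S$ into a near part and a far part with the cutoff $f(Z/R)$. For $x$ in the core and $|Z|\le2R$, (4.4) and (5.2) give
$$
\varepsilon|\Delta|^{-\alpha}\,dz=M\ell_0\,(Z^2+\zeta^2)^{-\alpha/2}(1+\mathcal O(r))\,dZ . \tag{5.3}
$$
The integral of $(Z^2+\zeta^2)^{-\alpha/2}$ over $|Z|\le2R$, $|\zeta|\le5$ is at most $CR$.

(1) The near part of $\mathsf u_1[\bar g]=-\varepsilon\mathcal S\bar g_\rho$ equals
$$
-M\ell_0\Big(\iint f(Z/R)\,(Z^2+\zeta^2)^{-\alpha/2}f'(\rho+\zeta)\,dZ\,d\zeta+\mathcal O(rR)\Big).
$$
Since $\int f'=0$, we may subtract $(Z^2+1)^{-\alpha/2}$ from the kernel. We can then remove the cutoff with error $\mathcal O(R^{-1})$. The result is $M\ell_0(U+\mathcal O(\sigma^4))$.

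Differentiate the far part once in $\rho$, with $\rho'$ fixed. This produces a factor $\ell(t,x)$ and a kernel of degree $-\alpha-1$. By (4.5), the derivative is $\mathcal O(\varepsilon\ell_0(R\ell_0)^{-\alpha})=\mathcal O(M\ell_0R^{-\alpha})$. Also $\partial_\rho[V_1(t,X)]=\mathcal O(\ell_0)$. Now integrate from $\rho=0$ and use (2.1) and $U(0)=0$.

(2) We have $\ell p=\mathcal O(\ell_0)$, so $\varepsilon\mathcal S(\ell p)=\mathcal O(r^2\ell_0)$. The first claim follows from (4.3).

For the second, split $\varepsilon\mathcal Sp_\rho$ with the cutoff $f(Z)$ instead. The near part is $\mathcal O(M\ell_0)$ by (5.3). In the far part, integrate by parts in $\rho'$. This produces $\ell p=\mathcal O(\ell_0)$, evaluated at the source point, and a kernel of degree $-\alpha-1$. The result is $\mathcal O(\varepsilon\ell_0^{1-\alpha})=\mathcal O(M\ell_0)$.

(3) Write $k=k_\nu$. In the far part, integrate by parts in $x'$ using $e_\nu=\frac{\ell_0}{ik\varphi_x}\partial_{x}e_\nu$. By (4.5), each integration gains a factor
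$$
\lesssim\frac{\ell_0}{|k|}\Big(\frac1{R\ell_0}+\frac1r\Big)\lesssim\sigma^2 .
$$
The same holds after any fixed number of differentiations, each of which costs at most $e^{CL}$. So the far part is negligible on the whole strip.

The near part vanishes unless $x$ is within $2R\ell_0\le r^2$ of the $x$-support of $b$. There,
$$
e_\nu(x+z)=e_\nu(x)\,e^{ikZ}(1+\mathcal O(rR)),\qquad b(x+z,\cdot)=b(x,\cdot)+\mathcal O(re^{|\nu|s}).
$$
Use (5.3) and $rR^2=R^{-1}\le\sigma^4$, and remove the cutoff by the same integration by parts. Up to a negligible function, this gives
$$
\varepsilon\mathcal S(e_\nu b)=M\ell_0\,e_\nu\big(G_kb+\mathcal O(\sigma^4e^{|\nu|s})\big).
$$
Apply this formula to $b_\rho$ and to $\ell b/\ell_0$, and insert the results in (4.3). By (3.1), the functions $G_kb_\rho$, $kG_kb$ and $\sigma^2G_kb$ are all $\mathcal O(e^{|\nu|s})$. Together with (5.2), this proves (3). ∎

Let $p=e_\nu b$ be a $\nu$-term of size $A\le1$, and let $p'$ be a $\nu'$-term of size $A'\le1$. We claim that, up to negligible functions,
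$$
\mathcal Ap=e_\nu(\sigma\partial_s+\mathcal L_{k_\nu})b+\big(\text{a $\nu$-term of size }\sigma^4A\big), \tag{5.4}
$$
$$
\mathcal B(p,p')\ \text{ is a $(\nu+\nu')$-term of size }AA'. \tag{5.5}
$$

For (5.4), note first that $M^{-1}\bar Db-\sigma b_s$ is smaller than $b$ by a factor $r$. Next, by Lemma 6(1),
$$
M^{-1}\bar De_\nu=\frac{ik_\nu}{M\ell_0}(v+a_1-\hat v)\varphi_xe_\nu=ik_\nu\big(U+\mathcal O(\sigma^4)\big)e_\nu .
$$
Finally, by Lemma 6(2) and (3), $M^{-1}\mathsf u[p]\cdot\nabla\bar g$ supplies the term $ik_\nu f'G_{k_\nu}b$ if $\nu\ne0$, and only an error if $\nu=0$.

For (5.5), $\partial_x$ costs at most $\ell_0^{-1}$ on the core, where $\mathsf u_1$ has size $M\ell_0$ and $\mathsf u_2$ has size $M$. Outside the core only $0$-terms occur, and there $\partial_x$ costs $r^{-1}\le M$. The weights satisfy $e^{|\nu|s}e^{|\nu'|s}\le e^{|\nu+\nu'|s}$ because $s\le0$.

In both claims the support conditions hold because every product contains a derivative of $\bar g$, $p$ or $p'$.

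### 5.2. An approximate inverse

**Lemma 7.** *Let $e_\nu E$ be a $\nu$-term of size $A\le\sigma^2$. There is a $\nu$-term $p=e_\nu b$ such that $\mathcal Ap-e_\nu E$ is, up to a negligible function, a $\nu$-term of size $\mu^8A$. The size of $p$ is $\sigma^{-2}A$ if $|j_\nu|=1$, and $\mu^8\sigma^{-2}A$ otherwise.*

**Proof.** By (5.4) it suffices to invert $\sigma\partial_s+\mathcal L_k$ approximately. Write $k=k_\nu$, $j=j_\nu$ and $n=n_\nu$.

*Case $|j|\ge2$.* Take $b=\mathcal L_{jk_*}^{-1}E$. The error has size $\sigma A$.

*Case $j=0$.* Here $|k|\le C\sigma^2$. By (3.1), $\mathcal L_k=\mathcal Z+O(\sigma^2)$, where
$$
\mathcal Zb=ikP_k(1)\,f'\int b\,d\rho,\qquad \mathcal Z=O(\sigma^\alpha),\qquad\mathcal Z^2=0 .
$$
For $\nu=0$ we take $\mathcal Z=0$. Let $\partial_s^{-1}$ denote integration from $s=-2L^2$, and set
$$
b=\sigma^{-1}\partial_s^{-1}E-\sigma^{-2}\mathcal Z\,\partial_s^{-2}E .
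$$
Then $(\sigma\partial_s+\mathcal Z)b=E$. Integration costs only a factor $L^2$, and at fixed $x$ the width $\ell$ varies by a bounded factor in the window. So $b$ has size $(\sigma^{-1}+\sigma^{\alpha-2})A\le2\mu^8\sigma^{-2}A$, and the error has size $\mu^8A$.

*Case $j=1$.* Solve $Y_{ss}-nY=\pi(E)$ with $Y=0$ for $s\le-2L^2$. Since $n\le|\nu|^2$, the Green function is bounded by $(s-s')e^{|\nu|(s-s')}$. Thus $Y=\mathcal O(Ae^{|\nu|s})$. Put
$$
b=\sigma^{-2}Yw_0+\sigma^{-1}Y_sw_1+Q\big(E-Y_{ss}w_1+n\beta Y\mathcal L'w_0\big). \tag{5.6}
$$
The argument of $Q$ is annihilated by $\pi$, so $\mathcal LQ$ acts on it as the identity. Now use $\mathcal L_k=\mathcal L-n\beta\sigma^2\mathcal L'+O(\sigma^4)$ and Lemma 3. In $(\sigma\partial_s+\mathcal L_k)b$, the terms of order $\sigma^{-2}$ and $\sigma^{-1}$ vanish, and those of order $1$ sum to $E$. The error has size $\sigma A$.

The case $j=-1$ follows by complex conjugation. ∎

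### 5.3. Construction of the wave

Let $\Pi p=\frac12\operatorname{Re}\big(p(x,\rho)+p(-x,-\rho)\big)$. Conjugation and reflection commute with $\mathcal A$, and each maps $\nu$-terms to $(-\nu)$-terms of the same size.

Use (5.6) with $E=0$ in two cases. For $\nu=(1,0)$ take $Y=\sigma^2e^s$, and for $\nu=(0,1)$ take $Y=\sigma^2e^{2s}$. In both cases $Y_{ss}=n_\nu Y$. We obtain $b_1,b_2$ with
$$
b_l=e^{ls}\big(w_0+\mathcal O(\sigma)\big),\qquad(\sigma\partial_s+\mathcal L_{k_\nu})b_l=\mathcal O(\sigma^3e^{ls}).
$$
Define
$$
p_0=-c_0\,\delta\,f(x/r)\,f(s/L^2)\;\Pi\big(3e_{(1,0)}b_1-2e_{(0,1)}b_2\big),\qquad c_0=\frac1{k_*^2\,U'(0)\,\psi(0)} . \tag{5.7}
$$
We use two growing waves so that their combined amplitude $3e^s-2e^{2s}$ is *decreasing* at $s=0$. This is needed in Section 7.

Say that a finite sum of terms has *size $(A,B)$* if its terms with $j_\nu$ odd have size $A$ and its terms with $j_\nu$ even have size $B$. Residuals are understood up to negligible functions.

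The derivative of $f(s/L^2)$ is supported where $e^s\le e^{-L^2}$, so it contributes a negligible error. By (5.4) and (5.5), $\mathcal R(p_0)$ has size $(\delta\sigma^3,\delta^2)$, and hence size $(\sigma^4,\sigma^4\mu^{-4})$.

Suppose that $p=\Pi p$ has size $(\delta,\delta\mu^6)$, and that $\mathcal R(p)$ has size $(A,A\mu^{-4})$ with $A\le\sigma^4$. Apply Lemma 7 to each term of $-\mathcal R(p)$, sum, and apply $\Pi$. This gives a correction $p'$ of size
$$
(A\sigma^{-2},\,A\mu^4\sigma^{-2})\le(\delta\mu^2,\,\delta\mu^6).
$$
We have
$$
\mathcal R(p+p')=\big(\mathcal R(p)+\mathcal Ap'\big)+\mathcal B(p,p')+\mathcal B(p',p+p').
$$
The first bracket has size $(\mu^8A,\mu^4A)$. The index $j_\nu$ is additive in (5.5), and $\delta\sigma^{-2}=\mu^{-2}$. So the bilinear terms have size $(\mu^2A,\mu^{-2}A)$. The hypothesis is thus reproduced with $\mu^2A$ in place of $A$.

After a number of steps depending only on $\alpha$ and $m$, we reach a real, even $p$ such that
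$$
p-p_0\ \text{ is a sum of terms of size }\delta\mu^2,\qquad
M\mathcal R(p)\ \text{ is a sum of terms of size }r\ell_0^m , \tag{5.8}
$$
the latter up to a negligible function. Extend $p$ by zero to earlier times.

## 6. The force

Let $\chi(t)=1-f((t-t_*)/r)$ for $t\ge t_*$, and $\chi=0$ before. Since $1-t_*\gtrsim1$, the window starts after $t_*+2r$. Put
$$
\vartheta_0=\chi(t)\,\vartheta[\bar g+p].
$$
In strip coordinates, $\partial_{x_2}=\ell^{-1}\partial_\rho$, while $\partial_t$ and $\partial_{x_1}$ each acquire an extra term $\mathcal T(1/\ell)\,\partial_\rho$. So each physical derivative of $\bar g$ or of a $\nu$-term costs $\lesssim\ell_0^{-1}$, and
$$
|\nabla_{t,x}^j\vartheta_0|\lesssim\varepsilon\ell_0^{-j}\qquad\text{for each fixed }j. \tag{6.1}
$$
By interpolation,
$$
\|\vartheta_0(t)\|_{C^{\alpha(1-1/m)}}\lesssim M\ell_0^{\alpha/m}\le r^{18}.
$$

The increment of the force is
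$$
\mathcal N(\Theta+\vartheta_0)-\mathcal N(\Theta)=\big[\partial_t\vartheta_0+(V+u[\vartheta_0])\cdot\nabla\vartheta_0\big]+u[\vartheta_0]\cdot\nabla\Theta .
$$
We show that its $C^m$ norm is $\lesssim r$.

*The bracket for $t\ge t_*+2r$.* The bound follows from (5.1), Lemma 5 and (5.8).

*The bracket for $t\le t_*+2r$.* Here $p=0$, and $\ell\ge r/2$ because $|D\log\ell|\lesssim1$. In strip coordinates the bracket is
$$
\varepsilon\big(\chi'\bar g+\chi\bar D\bar g+(\chi^2-\chi)\,\mathsf u[\bar g]\cdot\nabla\bar g\big).
$$
By (4.3) and (4.6), $\mathsf u[\bar g]=\mathcal T(r)$ at these times. So the physical $C^m$ norm is $\lesssim\varepsilon r^{-m-1}\le r$.

*The last term.* If $\nabla\Theta(t,y)\neq0$, then by (S2) the point $y$ is at distance at least $1/(2K)$ from the strip. At such points
$$
u[\vartheta_0](t,y)=\varepsilon\chi\iint\big(\nabla^\perp|\cdot|^{-\alpha}\big)(y-X)\;\ell\,(\bar g+p)\,dx\,d\rho ,
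$$
and the kernel is $\mathcal T(1)$. The terms of $p$ with $\nu\ne0$ contribute a negligible amount, by integration by parts in $x$. On the remaining terms each derivative in $(t,y)$ costs at most $M$. The $C^m$ norm is therefore $\lesssim\varepsilon M^m\le r$.

It remains to obtain bounds on all derivatives with the fixed constants $C_j$. Let $\lambda=e^{-L^{3/2}}$ and mollify in space and time:
$$
\vartheta=\vartheta_0*\phi_\lambda,\qquad\phi_\lambda=\lambda^{-3}\phi(\cdot/\lambda).
$$
Only past values of $\vartheta_0$ enter. So $\vartheta$ is defined up to $t=1$, is even, and satisfies (P1).

By (6.1), $\vartheta-\vartheta_0$ is negligible. Hence so are its velocity and the resulting change in $\mathcal N$. This proves (P2).

Finally, put $K'=e^{L^2}$, the value of $K$ for an $L^4$-stage. Since $|\vartheta_0|\le1$, for every $j\ge0$,
$$
|\nabla_{t,x}^j(\Theta+\vartheta)|\le C_j\big(K^{j+1}+\lambda^{-j}\big)\le C_j(K')^{j+1}. \tag{6.2}
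$$

## 7. The next stage

### 7.1. The velocity near the origin

Let $V'=u[\Theta+\vartheta]$, and put
$$
\Lambda=L^4,\qquad\omega=\sqrt\delta=\sigma/\mu,\qquad\tau=\omega M(t-1),\qquad\text{so that}\quad s=\mu\tau .
$$
Let $t'_*$ be the time at which $\tau=-\Lambda$. It lies in the window, so $t_*'>t_*$ and $t_*'\ge1-1/\Lambda$.

Write the physical position as $\ell_0(y_1,y_2)$. Consider $t\ge t_*'$, $|y_1|\le\Lambda^2$ and $|y_2|\le1$. There the cutoffs in (5.7) equal $1$. In this subsection $O(A)$ denotes a function whose spatial $C^1$ norm, in the rescaled variables in use, is $\lesssim A$.

The functions $H$, $\varphi$ and $\hat v$ are odd in $x$ and $\mathcal T(1)$. With (5.2), this gives
$$
\rho=y_2+O(r),\qquad\varphi/\ell_0=y_1+O(r),\qquad\partial_xX_2=O(r),\qquad \hat v,\ \partial_tX_2=O(\ell_0).
$$
Up to the negligible mollification error,
$$
V_1'=v+a_1+\mathsf u_1[p],\qquad V_2'=\ell\,(a_2+\mathsf u_2[p])+\partial_tX_2+V_1'\,\partial_xX_2 .
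$$
Lemma 6, (5.7) and (5.8) now yield
$$
\frac{V'_1}{M\ell_0}=U(y_2)+O(\delta),\qquad
\frac{V_2'}{M\ell_0}=c_0k_*\delta\,(3e^s-2e^{2s})\,\psi(y_2)\sin(k_*y_1)+O(\delta\mu^2). \tag{7.1}
$$

For the rest of the paper, rename
$$
x=k_*y_1,\qquad y=k_*U'(0)\,y_2/\omega .
$$
We have $3e^s-2e^{2s}=1-\mu\tau+O(\mu^2)$ and $\omega\le\mu^7$. So in the box $|x|\le10\Lambda$, $|y|\le10$, for $-\Lambda\le\tau\le0$, the trajectories of $V'$ obey
$$
\dot x=y+E_1,\qquad\dot y=A(\tau)\sin x+E_2,\qquad A(\tau)=1-\mu\tau . \tag{7.2}
$$
Dots denote $\tau$-derivatives. The error $E$ is odd in $(x,y)$ and is $O(\mu^2)$. For large $L$, therefore,
$$
|E|+|\nabla E|\le\mu^{7/4}.
$$

### 7.2. A slowly weakening pendulum

Because $A$ decreases, particles leaving the origin pass over all the later saddles. The next lemma shows that the curve they form does not fold. From here on, $O(\cdot)$ and $o(1)$ have their usual meaning as $L\to\infty$. Recall that $\mu^c\Lambda^C\to0$ for all $c,C>0$.

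**Lemma 8.** *Solve (7.2) with $(x,y)=\xi\,(1,\sqrt{A(-\Lambda)})$ at $\tau=-\Lambda$, where $|\xi|\le\mu$. The solutions stay in the box, and*
$$
0<x_\xi\le Ce^\Lambda,\qquad|y_\xi|\le Cx_\xi,\qquad x_\xi(\tau)\ge c\sqrt\mu\;x_\xi(\tau')\quad(\tau'\le\tau).
$$
*Moreover $x_\xi\ge ce^\Lambda$ at $\tau=0$, $\xi=0$.*

**Proof.** By oddness and continuity we may take $\xi>0$ in Steps 1 and 2. Put
$$
\bar x=\min(x,1),\qquad W=1-\cos x,\qquad\mathcal E=\tfrac12y^2-AW .
$$
Initially $0<\mathcal E\le\xi^4$, and along the motion
$$
\dot{\mathcal E}=\mu W+yE_2-AE_1\sin x . \tag{7.3}
$$

*Step 1: the trajectory.* Assume, as a bootstrap hypothesis, that $\mathcal E\ge0$ and $0<\mu^{3/5}\bar x\le y\le5\bar x$. Then $\sin^2x\le2W\le y^2$. Since $E$ vanishes at the origin, $|E|\le C\mu^{7/4}\bar x$. So $\dot x=(1+o(1))y$. Hence $x$ increases and $x\le6\Lambda$. By (7.3),
$$
\frac{d\mathcal E}{dx}=(1+o(1))\,\mu\,\frac Wy+O(\mu^{7/4}\bar x),\qquad\frac W{5\bar x}\le\frac Wy\le3\bar x .
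$$
Since $\int_\xi^xW/\bar x\ge c\int_\xi^x\bar x$, we obtain
$$
c\mu\int_\xi^x\bar x\;\le\;\mathcal E-\mathcal E(-\Lambda)\;\le\;C\mu\int_\xi^x\bar x\;\le\;C\mu\Lambda\bar x^2 .
$$
Now $y^2=2AW+2\mathcal E$ and $2W\le4\bar x^2$. For the lower bound on $y$, use $W$ when $x\le1$ and $\mathcal E$ when $x\ge1$. This gives
$$
\mathcal E>0,\qquad c\sqrt\mu\,\bar x\le y\le3\bar x,\qquad y\ge c\,\xi , \tag{7.4}
$$
which closes the bootstrap.

*Step 2: the tangent vector.* Put $a=x_\xi/y$ and $b=\mathcal E_\xi-\mu aW$. Then
$$
x_\xi=ay,\qquad y_\xi=aA\sin x+\frac{b+\mu aW}y .
$$
Initially $a=a_0:=1/(\xi\sqrt{A(-\Lambda)})$ and $|b|\le C\mu\xi^2a_0$.

Assume, as a second bootstrap hypothesis, that $a_0/2\le a\le2a_0$ and $|b|\le a_0y^2$. Then $|x_\xi|+|y_\xi|\le Ca_0y$. Differentiate (7.2) in $\xi$ and use (7.4) to get
$$
\dot a=\frac{b+\mu aW}{y^2}+\frac{\partial_\xi E_1-aE_2}y=\frac b{y^2}+O(\mu a_0).
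$$
Next differentiate (7.3) in $\xi$. The term $\mu W_\xi=\mu ay\sin x$ cancels the main part of $\mu a\dot W$, which leaves
$$
\dot b=-\mu\dot aW+O(\mu^{7/4}a_0\bar x^2)=O\big(\mu|b|+\mu^{7/4}a_0\bar x^2\big).
$$
Since $\bar x$ is nondecreasing, Gronwall's inequality and (7.4) give
$$
|b|\le Ca_0\big(\mu\xi^2+\mu^{7/4}\Lambda\bar x^2\big)\le C\mu^{3/4}\Lambda\,a_0y^2 .
$$
Hence $a=(1+O(\mu^{3/4}\Lambda^2))a_0$, and this bootstrap closes too.

Thus $x_\xi=(1+o(1))a_0y>0$ and $|y_\xi|\le Cx_\xi$. The inequality $x_\xi(\tau)\ge c\sqrt\mu\,x_\xi(\tau')$ follows from (7.4) and the monotonicity of $\bar x$.

*Step 3: the stretching.* The Jacobian matrix of the field in (7.2) has norm at most $1+C\mu\Lambda$. So $|x_\xi|+|y_\xi|\le Ce^{\tau+\Lambda}$. At $\xi=0$,
$$
\frac d{d\tau}(x_\xi+y_\xi)=(x_\xi+y_\xi)+O(\mu\Lambda e^{\tau+\Lambda}).
$$
Therefore $x_\xi+y_\xi=(2+o(1))e^\Lambda$ at $\tau=0$. Together with $|y_\xi|\le Cx_\xi$, this gives the last claim. ∎

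### 7.3. End of the proof of Proposition 2

Let $\mathbf d'$ be the physical direction of the initial segment in Lemma 8. The half-length of that segment is at least $c\mu\ell_0\ge1/K'$, so the lemma applies to the whole curve $\gamma'$.

The physical tangent vector is a constant multiple of $(x_\xi,\;\omega y_\xi/U'(0))$. Its slope is $O(\omega)$. When it is normalized to have length $1$ at time $t'_*$, its length is $(1+o(1))x_\xi$. Since $c\sqrt\mu\ge1/K'$, Lemma 8 gives (S3)–(S5) with $\Lambda$ and $K'$ in place of $L$ and $K$.

The curve stays in $\{|x_1|\le C\Lambda\ell_0,\ |x_2|\le C\omega\ell_0\}$. In particular $|\gamma'|\le1/L$. With (P1) and (6.2), this gives (S1).

Throughout the window, $\bar g+p=1$ on the part of the core where $|\rho|\le1$. Hence, for $t\ge t_*'$, we have $\vartheta=\varepsilon$ on $\{|x_1|\le\Lambda^2\ell_0,\ |x_2|\le\ell_0/2\}$. Also $\Theta(t,\cdot)$ is constant on $B_{1/K}$, by (S2) with $\xi=0$. This proves (S2) for the new stage.

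Finally, (7.1) gives $\partial_2V_1'(t_*',0)=(U'(0)+o(1))M$. The function $x_2\mapsto\Theta'(t_*',0,x_2)$ is constant for $|x_2|\le\ell_0/2$, and is smaller by $\varepsilon$ at $x_2=3\ell_0$. Its $C^\alpha$ norm is therefore at least $c\,\varepsilon\ell_0^{-\alpha}=cM$. Since $M$ is exponentially large in $L$, (P3) follows.

This proves Proposition 2, and with it Theorem 1. ∎
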